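\documentclass[reqno,11pt]{article}
\usepackage[margin=1.2in,a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\Lcl}{L^{\mathrm{cl}}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{The Lieb--Thirring conjecture for screened Coulomb potentials\\ and the Thomas--Fermi bound for atoms%
\footnote{{\bf MSC(2020):} Primary 35P15. Secondary 81V45, 81Q20, 34L15.
{\bf Keywords:} Schr\"odinger operator, eigenvalues, Lieb--Thirring inequality, Thomas--Fermi theory, lattice sums.}}
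\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimension three, the Lieb--Thirring conjecture (1976) says that the sum of the moduli of the negative eigenvalues of a Schr\"odinger operator never exceeds its semiclassical approximation. This is known for the shifted Coulomb potential, whose spectrum is explicit. We prove it for the potential of a nucleus screened by an arbitrary spherically symmetric charge cloud. We deduce that the Thomas--Fermi energy is a lower bound for the Hartree energy of every atom and ion. We then show that it is a strict lower bound for the true many-body ground state energy of every neutral atom, which was previously known only for nuclear charges above an unspecified threshold. Our approach resembles in outline the proof of P\'olya's conjecture for balls by Filonov, Levitin, Polterovich, and Sher: we replace the semiclassical asymptotics of the radial equations by a uniform one-sided bound, and compare the weighted sum over the angular momenta with an integral.
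\end{abstract}

{\small\tableofcontents}

\section{The Lieb--Thirring conjecture and Thomas--Fermi theory}\label{sec:intro}

Let $V$ be a real potential on $\R^3$ with $V_+\in L^{5/2}(\R^3)$, where $t_\pm:=\max\{\pm t,0\}$. We write $\Tr(-\Delta-V)_-$ for the sum of the moduli of the negative eigenvalues of $-\Delta-V$. Lieb and Thirring \cite{LT75,LT76} proved that
\begin{equation}\label{eq:LT}
\Tr(-\Delta-V)_-\le C\,\Lcl\int_{\R^3}V_+^{5/2}\,\dr x,\qquad \Lcl:=\frac{1}{15\pi^2},
\end{equation}
with a universal constant $C$. Weyl's law forces $C\ge1$, and they conjectured that \eqref{eq:LT} holds with $C=1$.

The conjecture is open. The inequality holds with $C=1.456$ by \cite{FHJN}, and with $C=2/\sqrt3$ by the recent work of Read and Schulz \cite{RS}. The semiclassical constant is known to be valid for the moments of the eigenvalues of order at least $3/2$ \cite{LW}. It can also be approached at the price of a gradient term, see \cite{Nam,SS}. Among potentials with a Coulomb singularity, \eqref{eq:LT} with $C=1$ has been verified for $V=Z/|x|-\mu$ by summing the explicit eigenvalues, see \cite[\S5.2.2]{FLW}. We refer to \cite{CWZ} for higher dimensions and to \cite{FHN} for further sharp bounds for this potential.

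Much of the interest in the value $C=1$ comes from atomic physics. Consider the Hamiltonian of $N$ electrons and a nucleus of charge $Z$,
\[
H_{N,Z}:=\sum_{i=1}^N\left(-\Delta_i-\frac{Z}{|x_i|}\right)+\sum_{1\le i<j\le N}\frac{1}{|x_i-x_j|}
\qquad\text{in }\bigwedge\nolimits^{N}L^2(\R^3;\mathbb{C}^2),
\]
and let $E(N,Z)$ be the bottom of its spectrum. Set
\[
D(\rho):=\frac12\iint\frac{\rho(x)\rho(x')}{|x-x'|}\,\dr x\,\dr x',\qquad K:=\frac35(3\pi^2)^{2/3}.
\]
The \emph{Thomas--Fermi energy} is
\[
E^\TF(N,Z):=\inf\left\{K\int\rho^{5/3}-Z\int\frac{\rho}{|x|}+D(\rho):\ \rho\ge0,\ \int\rho\le N\right\}.
\]
We recall from \cite{LS,Lieb} that there is a unique minimiser $\rho^\TF$. It is radial, has mass $\min\{N,Z\}$, and satisfies
\begin{equation}\label{eq:TFeq}
\frac53K\left(\rho^\TF\right)^{2/3}=V^\TF_+,\qquad V^\TF:=\frac{Z}{|x|}-\rho^\TF*\frac1{|x|}-\mu,
\end{equation}
with a constant $\mu\ge0$ which vanishes for $N\ge Z$. Consequently,
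\begin{equation}\label{eq:TFdual}
E^\TF(N,Z)=-2\Lcl\int\left(V^\TF_+\right)^{5/2}-D(\rho^\TF)-\mu N.
\end{equation}
For $N\ge Z$ the energy does not depend on $N$ and equals\footnote{We have $e_0=\frac37\left(\frac{4}{3\pi}\right)^{2/3}|\chi'(0)|=0.38437\ldots$, where $\chi$ is the Thomas--Fermi function and $\chi'(0)=-1.58807\ldots$; see \cite{Lieb}, and \cite{FS} for a treatment of $\chi$ in interval arithmetic. In Hartree's units, where the kinetic energy is $-\frac12\Delta$, all the energies are doubled.}
\begin{equation}\label{eq:e0}
E^\TF(Z)=-e_0Z^{7/3},\qquad 0.384<e_0<0.385.
\end{equation}

Lieb and Simon \cite{LS} showed that $E^\TF(Z)$ is the leading term of $E(Z,Z)$. The next term, the \emph{Scott correction}, was established in \cite{Hughes,SW87,SW89}:
\begin{equation}\label{eq:scott}
E(Z,Z)=E^\TF(Z)+\frac14Z^2+o(Z^2)\qquad\text{as }Z\to+\infty.
\end{equation}
It follows that
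\begin{equation}\label{eq:question}
E(Z,Z)>E^\TF(Z)
\end{equation}
once $Z$ is large enough, but \eqref{eq:scott} does not say how large. The explicit lower bounds of Thomas--Fermi type, such as those in \cite{LT75,HLT,Thirring}, either have a worse constant in front of $Z^{7/3}$ or contain a negative error term. Even the full Lieb--Thirring conjecture would only give \eqref{eq:question} up to a negative exchange term. To the best of our knowledge, the question of whether \eqref{eq:question} holds for \emph{all} atoms has remained open.

\medskip

Our first result settles the Lieb--Thirring conjecture for the potentials which occur in this problem. We identify a radial function $V$ on $\R^3$ with a function of $r=|x|$, and call it a \emph{screened Coulomb potential} if $rV(r)$ is convex on $(0,+\infty)$. Equivalently, $V$ is radial and subharmonic away from the origin. Examples are the Yukawa potential and all the potentials $Z/|x|-\rho*|x|^{-1}-\mu$ with a radial $\rho\ge0$.

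\begin{theorem}\label{thm:LT}
For every screened Coulomb potential $V$ with $V_+\in L^{5/2}(\R^3)$,
\[
\Tr(-\Delta-V)_-\le\Lcl\int_{\R^3}V_+^{5/2}\,\dr x.
\]
\end{theorem}

\begin{remark}
The class is invariant under multiplication by positive constants, so Weyl's law shows that $\Lcl$ is optimal. It is also invariant under $V\mapsto V-\mu$, so the argument of \cite{AL} extends Theorem \ref{thm:LT} to the eigenvalue moments of every order greater than one.
\end{remark}

The positive part of a screened Coulomb potential is again one, and replacing $V$ by $V_+$ lowers the eigenvalues. We may therefore assume that $V\ge0$. The condition $V\in L^{5/2}(\R^3)$ then forces the convex function $U(r)=rV(r)$ to decrease to zero, and hence
\begin{equation}\label{eq:shells}
V(r)=\int_0^\infty V_R(r)\,\dr\sigma(R),\qquad V_R(r):=\left(\frac1r-\frac1R\right)_+,
\end{equation}
with the non-negative measure $\dr\sigma(R)=R\,\dr U'(R)$. One should think of $\sigma$ as the radial distribution of the screening charge. In these terms we also obtain a remainder of the order of the Scott correction.

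\begin{theorem}\label{thm:LTrem}
Let $V\in L^{5/2}(\R^3)$ be given by \eqref{eq:shells}, and suppose that $Z:=\int\dr\sigma$ and $\Phi:=\int R^{-1}\,\dr\sigma(R)$ are finite and positive. Then
\[
\Tr(-\Delta-V)_-\le\Lcl\int_{\R^3}V^{5/2}\,\dr x-0.039\,Z^2+0.065\,Z\sqrt\Phi+0.2\,\Phi.
\]
\end{theorem}

For an operator $0\le\Gamma\le1$ in $L^2(\R^3;\mathbb{C}^2)$ with finite trace, finite kinetic energy, and density $\rho_\Gamma$, let
\[
\mathcal{E}_Z(\Gamma):=\Tr(-\Delta\Gamma)-Z\int\frac{\rho_\Gamma}{|x|}+D(\rho_\Gamma)
\]
be its \emph{Hartree} (or reduced Hartree--Fock) \emph{energy}. No symmetry of $\Gamma$ is assumed.

\begin{cor}\label{cor:hartree}
For all real $N,Z>0$ and all $\Gamma$ with $\Tr\Gamma\le N$, we have $\mathcal{E}_Z(\Gamma)\ge E^\TF(N,Z)$.
\end{cor}

\begin{proof}
Since $D(\rho_\Gamma-\rho^\TF)\ge0$ and $\mu\ge0$,
\[
\mathcal{E}_Z(\Gamma)\ge\Tr\left((-\Delta-V^\TF)\Gamma\right)-D(\rho^\TF)-\mu N.
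\]
Taking account of the spin and of \eqref{eq:TFdual}, we get
\begin{equation}\label{eq:hartreegap}
\mathcal{E}_Z(\Gamma)-E^\TF(N,Z)\ge2\left(\Lcl\int\left(V^\TF_+\right)^{5/2}-\Tr(-\Delta-V^\TF)_-\right).
\end{equation}
The right-hand side is non-negative by Theorem \ref{thm:LT}.
\end{proof}

Our main result concerns the many-body problem itself.

\begin{theorem}\label{thm:atoms}
For all integers $1\le N\le Z$ we have $E(N,Z)>E^\TF(Z)$. In particular, \eqref{eq:question} holds for every neutral atom.
\end{theorem}

It is the combination of the following two statements.

\begin{theorem}\label{thm:heavy}
The inequality $E(N,Z)>E^\TF(Z)$ holds for $N\le Z$ and $Z\ge552$.
\end{theorem}

\begin{theorem}\label{thm:light}
The inequality $E(N,Z)>E^\TF(Z)$ holds for $N\le Z\le551$.
\end{theorem}

Theorem \ref{thm:heavy} is deduced from Theorem \ref{thm:LTrem}. For Theorem \ref{thm:light} we compare the atom with an exactly solvable model. The only numerical inputs taken from the literature are \eqref{eq:e0} and the two constants in \eqref{eq:LO} and \eqref{eq:kinetic} below. All other decimals are roundings of explicit elementary expressions.

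\begin{remark}
We do not prove the Lieb--Thirring conjecture for general potentials, or even for all radial ones. Our arguments do not apply to molecules. For positive ions, we obtain the stronger lower bound $E^\TF(N,Z)$ only in Hartree theory.
\end{remark}

\subsection*{Plan of the paper}
The scheme of the proof has a parallel in the work of Filonov, Levitin, Polterovich, and Sher \cite{FLPS} on P\'olya's conjecture. They bound the counting function of each radial equation by its Liouville--Green approximation, uniformly in all the parameters, and then bound the resulting weighted lattice sum by the Weyl integral. In \S\ref{sec:sep} we state a counterpart of these two steps for Schr\"odinger operators, Theorem \ref{thm:channels}, and we prove it in \S\ref{sec:channels}. It covers all non-zero angular momenta and leaves some room to spare. In \S\ref{sec:towards} we state that, for screened Coulomb potentials, the remaining angular momentum fits into this room; the proofs are in \S\ref{sec:swave}. Theorems \ref{thm:heavy} and \ref{thm:light} are proved in \S\ref{sec:heavy} and \S\ref{sec:light}, respectively.

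\section{Radial operators and the sum over the angular momenta}\label{sec:sep}

Let $V\ge0$ be a radial function in $L^{5/2}(\R^3)$. For a real $a\ge0$, consider the operator
\[
h_a:=-\frac{\dr^2}{\dr r^2}+\frac{a}{r^2}-V(r)\qquad\text{in }L^2(0,+\infty),
\]
defined by its quadratic form on $H^1_0(0,+\infty)$. The space $C_c^\infty(0,+\infty)$ is a form core. Let $\N(a,E)$ be the number of eigenvalues of $h_a$ below $-E<0$, and let
\[
S(a):=\Tr(h_a)_-=\int_0^\infty\N(a,E)\,\dr E.
\]
Separation of variables gives the weighted lattice sum
\begin{equation}\label{eq:sep}
\Tr(-\Delta-V)_-=\sum_{\ell=0}^\infty(2\ell+1)S\left(\ell(\ell+1)\right),
\end{equation}
which we have to compare with
\begin{equation}\label{eq:classical}
\Lcl\int_{\R^3}V^{5/2}\,\dr x=\frac{4}{15\pi}\int_0^\infty\left(r^2V(r)\right)^{5/2}\,\frac{\dr r}{r^3}.
\end{equation}

Set
\[
b(\theta):=\frac{2+6\theta-5\theta^2}{4}=\frac{19}{20}-\frac54\left(\theta-\frac35\right)^2,\qquad\theta\in[0,1],
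\]
so that $\frac12\le b\le\frac{19}{20}$. The following bound needs no assumption on the shape of $V$.

\begin{theorem}\label{thm:channels}
For every non-negative radial $V\in L^{5/2}(\R^3)$,
\[
\sum_{\ell=1}^\infty(2\ell+1)S\left(\ell(\ell+1)\right)\le\frac{4}{15\pi}\int_0^\infty\int_0^1\left(r^2V(r)-b(\theta)\right)_+^{5/2}\,\dr\theta\,\frac{\dr r}{r^3}.
\]
\end{theorem}

\begin{remark}
The right-hand side is at most $\Lcl\int\left(V-\frac{1}{2|x|^2}\right)_+^{5/2}\dr x$. Thus, for any radial potential, the conjectured inequality holds on the orthogonal complement of the radial functions.
\end{remark}

\section{Proof of Theorem \ref{thm:channels}}\label{sec:channels}

We use the sharp one-dimensional inequality for the squares of the eigenvalues \cite{LT76,AL}: if $U_+\in L^{5/2}(\R)$, then
\begin{equation}\label{eq:1D}
\Tr\left(-\frac{\dr^2}{\dr\xi^2}-U\right)_-^2\le\frac{8}{15\pi}\int_\R U_+^{5/2}\,\dr\xi.
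\end{equation}
It yields a uniform bound for $\N(a,E)$ along every ray issuing from the point $(a,E)=\left(\frac12,0\right)$.

\begin{prop}\label{prop:ray}
Let $k>0$ and $\theta_k(r):=(1+k^2r^2)^{-1}$. Then
\[
\int_0^\infty\N\left(\tfrac12+s,k^2s\right)2s\,\dr s\le\frac{8}{15\pi}\int_0^\infty\theta_k^2\left(r^2V-b(\theta_k)\right)_+^{5/2}\,\frac{\dr r}{r}.
\]
\end{prop}

\begin{remark}
Using the angular momentum as the spectral parameter of a problem on the line goes back to Glaser, Grosse, and Martin \cite{GGM}. If this is done at a fixed energy, then in dimension three one meets the first moment of the one-dimensional eigenvalues, for which the semiclassical bound is false. Moving the angular momentum and the energy together produces the second moment instead. The price is the term $\varphi''/\varphi$ below, which plays the role of the extra term in the comparison equation of \cite[\S3]{FLPS}. As there, it has a favourable sign.
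\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:ray}]
Write $\theta=\theta_k$, and set
\[
w(r):=\frac1{r^2}+k^2=\frac{1}{r^2\theta},\qquad\varphi:=w^{-1/4},\qquad\xi(r):=\int_1^r\sqrt{w(t)}\,\dr t.
\]
Then $\xi$ maps $(0,+\infty)$ diffeomorphically onto $\R$. From $r\varphi'/\varphi=\theta/2$ and $r\theta'=-2\theta(1-\theta)$ we obtain
\[
\frac{r^2\varphi''}{\varphi}=\frac{\theta^2}{4}-\frac\theta2-\theta(1-\theta)=\frac12-b(\theta).
\]
For $u\in C_c^\infty(0,+\infty)$, write $u(r)=\varphi(r)f(\xi(r))$. An integration by parts gives
\[
\int_0^\infty|u'|^2\,\dr r=\int_\R\left(|f'|^2-\frac{\varphi''}{w\varphi}|f|^2\right)\dr\xi,
\]
and $\int g|u|^2\,\dr r=\int(g/w)|f|^2\,\dr\xi$ for any locally integrable $g$. Hence
\[
\int_0^\infty\left(|u'|^2+\left(\frac{1}{2r^2}+sw-V\right)|u|^2\right)\dr r=\int_\R\left(|f'|^2+(s-U)|f|^2\right)\dr\xi,
\]
where $U:=\theta\left(r^2V-b(\theta)\right)$. The left-hand side is the form of $h_{1/2+s}+k^2s$. By the variational principle, $\N(\frac12+s,k^2s)$ does not exceed the number of eigenvalues of $-\dr^2/\dr\xi^2-U_+$ below $-s$. Integrating this number against $2s\,\dr s$ gives the sum of the squares of the negative eigenvalues. It remains to apply \eqref{eq:1D} and to substitute $\dr\xi=\theta^{-1/2}\,\dr r/r$.
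\end{proof}

We next compare the lattice sum with an integral. The shift by $\frac12$ is the one familiar from the Berezin--Li--Yau inequality on the two-sphere \cite{IL}.

\begin{lemma}\label{lem:lattice}
We have
\[
\sum_{\ell=1}^\infty(2\ell+1)S\left(\ell(\ell+1)\right)\le\int_{1/2}^\infty S(a)\,\dr a.
\]
\end{lemma}

\begin{proof}
By the variational principle, $S(a)$ is the supremum of $-\sum_j\langle h_au_j,u_j\rangle$ over the finite orthonormal families in $H^1_0(0,+\infty)$. It is thus a supremum of affine functions of $a$, and so it is convex. The interval $\left[\ell^2-\frac12,(\ell+1)^2-\frac12\right]$ has length $2\ell+1$ and midpoint $\ell(\ell+1)$. By Jensen's inequality, the integral of $S$ over this interval is at least $(2\ell+1)S(\ell(\ell+1))$. We sum over $\ell\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channels}]
Substitute $a=\frac12+s$ and $E=k^2s$, so that $\dr a\,\dr E=2sk\,\dr s\,\dr k$. By Proposition \ref{prop:ray},
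\[
\int_{1/2}^\infty\int_0^\infty\N(a,E)\,\dr E\,\dr a\le\frac{8}{15\pi}\int_0^\infty\int_0^\infty\theta_k^2\left(r^2V-b(\theta_k)\right)_+^{5/2}k\,\dr k\,\frac{\dr r}{r}.
\]
For a fixed $r$, we take $\theta=\theta_k(r)\in(0,1)$ as the new variable. Since $\theta_k^2\,k\,\dr k=|\dr\theta|/(2r^2)$, the result follows from Lemma \ref{lem:lattice}.
\end{proof}

\section{From the sum over the angular momenta to the Lieb--Thirring inequality}\label{sec:towards}

For $W\ge0$, set
\begin{equation}\label{eq:G}
G(W):=\frac{4}{15\pi}\int_0^1\left(W^{5/2}-(W-b(\theta))_+^{5/2}\right)\dr\theta=\frac{2}{3\pi}\int_0^1\int_0^{b(\theta)}(W-a)_+^{3/2}\,\dr a\,\dr\theta,
\end{equation}
and let
\[
A(V):=\int_0^\infty G\left(r^2V(r)\right)\frac{\dr r}{r^3}.
\]
Combining \eqref{eq:sep}, \eqref{eq:classical}, and Theorem \ref{thm:channels}, we get
\[
\Tr(-\Delta-V)_-\le\Lcl\int_{\R^3}V^{5/2}\,\dr x-\left(A(V)-S(0)\right).
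\]
Theorems \ref{thm:LT} and \ref{thm:LTrem} are therefore consequences of the next two results, which are proved in \S\ref{sec:swave}.

\begin{theorem}\label{thm:s1}
If $V\in L^{5/2}(\R^3)$ is of the form \eqref{eq:shells}, then $S(0)\le A(V)$.
\end{theorem}

\begin{theorem}\label{thm:s2}
Under the assumptions of Theorem \ref{thm:LTrem},
\[
A(V)-S(0)\ge0.039\,Z^2-0.065\,Z\sqrt\Phi-0.2\,\Phi.
\]
\end{theorem}

The rest of this section collects the elementary estimates that we need. The first concerns the Hulth\'en potential
\[
Y_\eta(r):=\frac{\eta}{e^{\eta r}-1}=\frac\eta2\coth\frac{\eta r}{2}-\frac\eta2,\qquad\eta>0.
\]
The replacement of the centrifugal term in its proof is known from \cite{GA}.

\begin{lemma}\label{lem:hulthen}
For all $\lambda,\eta>0$ and all integers $\ell\ge0$,
\[
\Tr\left(-\frac{\dr^2}{\dr r^2}+\frac{\ell(\ell+1)}{r^2}-\lambda Y_\eta\right)_-\le\sum_{n=\ell+1}^\infty\left(\frac{\lambda}{2n}-\frac{n\eta}{2}\right)_+^2.
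\]
\end{lemma}

\begin{proof}
We have $-Y_\eta'=Y_\eta^2+\eta Y_\eta=\frac{\eta^2}{4}\sinh^{-2}\frac{\eta r}{2}\le r^{-2}$. The operator is therefore bounded below by $P_{\ell+1}$, where
\[
P_n:=-\frac{\dr^2}{\dr r^2}+n(n-1)\left(Y_\eta^2+\eta Y_\eta\right)-\lambda Y_\eta.
\]
These are the exactly solvable Eckart operators \cite{CKS}. With $\varkappa_n:=\frac{\lambda}{2n}-\frac{n\eta}{2}$ and $Q_n:=\frac{\dr}{\dr r}-nY_\eta+\varkappa_n$, we have
\[
Q_n^*Q_n=P_n+\varkappa_n^2,\qquad Q_nQ_n^*=P_{n+1}+\varkappa_n^2,
\]
and $Q_n$ annihilates $(1-e^{-\eta r})^ne^{-\varkappa_nr}$. Thus $P_n\ge0$ if $\varkappa_n\le0$. Otherwise the negative eigenvalues of $P_n$ are $-\varkappa_n^2$ together with those of $P_{n+1}$. So the negative eigenvalues of $P_{\ell+1}$ are the numbers $-\varkappa_n^2$ with $n\ge\ell+1$ and $\varkappa_n>0$, and they are simple.
\end{proof}

\begin{lemma}\label{lem:sums}
For every $v>0$,
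\begin{align}
\sum_{n=1}^\infty\left(\frac1n-nv^2\right)_+^2&\le\frac{\pi^2}{6}-\frac{8v}{3}+v^2+\frac{v^4}{8},\label{eq:sum1}\\
\sum_{n=1}^\infty\left(1-n^2v^2\right)_+^2&\le\frac{8}{15v}-\frac12+\frac{v^2}{6}.\label{eq:sum2}
\end{align}
\end{lemma}

\begin{proof}
Let $f\in C^1[0,+\infty)$ be integrable and piecewise smooth, with $f'(0)=0$, and suppose that $f$, $f'$, $f''$ vanish at infinity. The third Bernoulli polynomial is bounded on $[0,1]$ by $\sqrt3/36$. The Euler--Maclaurin formula therefore gives
\[
\left|\sum_{n=1}^\infty f(n)-\int_0^\infty f(t)\,\dr t+\frac{f(0)}{2}\right|\le\frac{\sqrt3}{216}\operatorname{Var}f''\le\frac{\operatorname{Var}f''}{124},
\]
where $\operatorname{Var}$ is the total variation on $(0,+\infty)$.

For \eqref{eq:sum1}, take $f(t)=2v^2-v^4t^2$ for $t\le1/v$ and $f(t)=t^{-2}$ for $t\ge1/v$. The $n$th term of the sum is $n^{-2}-f(n)$, and we have $\int f=8v/3$, $f(0)=2v^2$, and $\operatorname{Var}f''=14v^4$. For \eqref{eq:sum2}, take $f(t)=(1-v^2t^2)_+^2$, for which $\int f=8/(15v)$, $f(0)=1$, and $\operatorname{Var}f''=20v^2$.
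\end{proof}

We now turn to $A(V)$. Direct integration gives
\begin{equation}\label{eq:moments}
\int_0^1b\,\dr\theta=\frac56,\qquad\int_0^1b^2\,\dr\theta=\frac{17}{24},
\end{equation}
and
\[
\beta:=\int_0^1\sqrt b\,\dr\theta=\frac{2\sqrt3+3\sqrt2}{20}+\frac{19\sqrt5}{100}\left(\arcsin\frac{2}{\sqrt{19}}+\arcsin\frac{3}{\sqrt{19}}\right)\in(0.9103,\,0.9104).
\]
Define
\[
I(R):=\int_0^\infty G'(r)V_R(r)\,\frac{\dr r}{r},\qquad R>0.
\]

\begin{lemma}\label{lem:tangent}
If $V$ is given by \eqref{eq:shells}, then for every $\kappa>0$,
\[
A(V)\ge\kappa\int_0^\infty I(\kappa R)\,\dr\sigma(R)-\frac\beta2\kappa^2.
\]
\end{lemma}

\begin{proof}
The second expression in \eqref{eq:G} shows that $G$ is convex and increasing. Since $\int_a^\infty(r-a)^{3/2}r^{-3}\,\dr r=\frac{3\pi}{8}a^{-1/2}$, it also shows that $\int_0^\infty G(r)r^{-3}\,\dr r=\beta/2$. Integrating by parts, we get $\int_0^\infty G'(r)r^{-2}\,\dr r=\beta$. We integrate the tangent line inequality
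\[
G(r^2V)\ge G(\kappa r)+G'(\kappa r)\left(r^2V-\kappa r\right)
\]
against $r^{-3}\,\dr r$, and obtain
\[
A(V)\ge\int_0^\infty G'(\kappa r)V(r)\,\frac{\dr r}{r}-\frac\beta2\kappa^2.
\]
Now insert \eqref{eq:shells} and use $V_R(r)=\kappa V_{\kappa R}(\kappa r)$.
\end{proof}

\begin{lemma}\label{lem:I}
Let $y=R^{-1/2}$. Then
\begin{alignat}{2}
I(R)&\ge\beta-1.0611\,y+0.507\,y^2-0.085\,y^3\qquad&&\text{if }y\le1,\label{eq:I1}\\
I(R)&\ge0.27/y&&\text{if }y\ge1.\label{eq:I2}
\end{alignat}
\end{lemma}

\begin{proof}
Let $y\le1$, so that $b(\theta)<R$ for all $\theta$. Differentiating \eqref{eq:G} and substituting $r=at$, we find
\[
I(R)=\frac1\pi\int_0^1\int_0^{b(\theta)}j\left(y\sqrt a\right)\frac{\dr a}{\sqrt a}\,\dr\theta,\qquad j(s):=\int_1^{1/s^2}\sqrt{t-1}\left(\frac1t-s^2\right)\frac{\dr t}{t}.
\]
Here $j(0)=\pi/2$, $j(1)=0$, and $j'(s)=-4\left(\sqrt{1-s^2}-s\arccos s\right)$, whence $j''(s)=2\pi-4\arcsin s$. The Taylor coefficients of $\arcsin$ are non-negative, so
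\[
j(s)=\frac\pi2-4s+\pi s^2-c(s)s^3
\]
with an increasing function $c$. From $j(1)=0$ we get $c(s)\le c(1)=\frac{3\pi}{2}-4<\frac34$. Using \eqref{eq:moments} and $\int_0^1b^{3/2}\,\dr\theta\ge(5/6)^{3/2}$, we arrive at
\[
I(R)\ge\beta-\frac{10}{3\pi}y+\frac23\left(\frac56\right)^{3/2}y^2-\frac{17}{64\pi}y^3,
\]
which implies \eqref{eq:I1}. In particular, $I(1)>0.27$.

Next, the function
\[
r^{-3/2}G'(r)=\frac{2}{3\pi}\int_0^1\left(1-\left(1-\frac{b(\theta)}{r}\right)_+^{3/2}\right)\dr\theta
\]
is non-increasing. Hence so is
\[
R^{-1/2}I(R)=\int_0^1R^{-3/2}G'(Rt)\left(\frac1t-1\right)\frac{\dr t}{t},
\]
and \eqref{eq:I2} follows.
\end{proof}

\section{Proof of Theorems \ref{thm:s1} and \ref{thm:s2}}\label{sec:swave}

For $\lambda,R>0$, let
\[
F(\lambda,R):=\sum_{n=1}^\infty\left(\frac{\lambda}{2n}-\frac nR\right)_+^2,\qquad M(\lambda,R):=I(R)-\frac1\lambda\left(F(\lambda,R)+\frac\beta2\right).
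\]
Note that $F(\lambda,R)=0$ if $\lambda R\le2$. Both theorems rest on the following estimate.

\begin{prop}\label{prop:M}
Let $R>0$ and $y=R^{-1/2}$.
\begin{itemize}
\item[(i)] There exists $\lambda>0$ such that $M(\lambda,R)>0$.
\item[(ii)] We have $M\left(\frac{10}{9},R\right)\ge0.0436-0.068\,y-0.2\,y^2$.
\end{itemize}
\end{prop}

\begin{remark}
Here is the idea. For the unscreened potential $V=1/r$ we have $S(0)=\pi^2/24=0.411\ldots$ and $A(V)=\beta/2=0.455\ldots$, so there is a margin of about ten per cent. For a general $V$ we bound $A(V)$ from below by a linear functional, namely its tangent at a Coulomb potential whose charge matches the kinetic energy of the bound states. By linearity it is then enough to test the single shells $V_R$. Proposition \ref{prop:M} says that none of them uses up the margin.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:M}]
Applying \eqref{eq:sum1} with $v^2=2/(\lambda R)$ gives
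\[
\frac{F(\lambda,R)}{\lambda}\le\frac{\pi^2}{24}\lambda-\frac{2\sqrt2}{3}\sqrt\lambda\,y+\frac{y^2}{2}+\frac{y^4}{8\lambda}.
\]
Together with \eqref{eq:I1}, this shows that for $y\le1$ and $\lambda\ge1$,
\begin{equation}\label{eq:M}
\begin{split}
M(\lambda,R)\ge{}&0.9103\left(1-\frac{1}{2\lambda}\right)-0.4113\,\lambda-\left(1.0611-0.9428\sqrt\lambda\right)y\\
&+0.007\,y^2-0.085\,y^3-\frac{y^4}{8\lambda}.
\end{split}
\end{equation}
We distinguish two cases.

\begin{description}
\item[Case $y\le1$.] For (i), take $\lambda=(1+y/2)^2$. Multiplying \eqref{eq:M} by $\lambda$ and expanding, we obtain
\[
\begin{split}
\lambda M(\lambda,R)&\ge0.0438-0.0306\,y-0.0294\,y^2+0.158\,y^3-0.1162\,y^4-0.0213\,y^5\\
&\ge\left(0.0438-0.031\,y-0.03\,y^2\right)+y^3\left(0.158-0.138\,y\right).
\end{split}
\]
On $\left[0,\frac34\right]$ the first summand is positive and the second is non-negative. On $\left[\frac34,1\right]$ the first summand is at least $-0.0172$. The second one attains its minimum over this interval at an endpoint, and so is at least $0.02$. This proves (i).

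For (ii), put $\lambda=\frac{10}{9}$ in \eqref{eq:M}. We get
\[
M\left(\tfrac{10}{9},R\right)\ge0.0436-0.068\,y-0.085\,y^3-0.1125\,y^4,
\]
and we use $y^4\le y^3\le y^2$.

\item[Case $y\ge1$.] For (i), take $\lambda=2y^2$. Then $F(\lambda,R)=0$, and \eqref{eq:I2} gives
\[
M(\lambda,R)\ge\frac{0.27}{y}-\frac{0.228}{y^2}>0.
\]
In (ii) we again have $F=0$, so $M\left(\frac{10}{9},R\right)\ge0.27/y-0.41$. The function $0.27/y+0.068\,y+0.2\,y^2$ is increasing for $y\ge1$, and its value at $y=1$ is $0.538>0.41+0.0436$. This proves (ii).\qedhere
\end{description}
\end{proof}

Let $u_1,\dots,u_J\in H^1_0(0,+\infty)$ be orthonormal in $L^2$, and set
\[
\varrho:=\sum_{j=1}^J|u_j|^2,\qquad\tau:=\sum_{j=1}^J\int_0^\infty|u_j'|^2\,\dr r>0.
\]
Then $S(0)$ is the larger of zero and the supremum of $\int V\varrho\,\dr r-\tau$ over all such families. Since $\coth t\ge1/t$ for $t>0$, we have $V_R\le Y_{2/R}$. Lemma \ref{lem:hulthen} with $\ell=0$ and the coupling constant $\kappa\lambda$ therefore yields
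\begin{equation}\label{eq:shellbound}
\kappa\lambda\int_0^\infty V_R\,\varrho\,\dr r-\tau\le F(\kappa\lambda,R)=\kappa^2F(\lambda,\kappa R)\qquad\text{for all }\kappa,\lambda,R>0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:s1}]
Given a family as above, define $\kappa$ by $\tau=\beta\kappa^2/2$. For each $R$, Proposition \ref{prop:M}(i) provides $\lambda$ with $M(\lambda,\kappa R)>0$. With this $\lambda$, \eqref{eq:shellbound} becomes
\[
\int_0^\infty V_R\,\varrho\,\dr r\le\frac\kappa\lambda\left(F(\lambda,\kappa R)+\frac\beta2\right)\le\kappa I(\kappa R).
\]
We integrate against $\dr\sigma(R)$ and apply Lemma \ref{lem:tangent}, which gives
\[
\int_0^\infty V\varrho\,\dr r-\tau\le\kappa\int_0^\infty I(\kappa R)\,\dr\sigma(R)-\frac\beta2\kappa^2\le A(V).
\]
As $A(V)\ge0$, taking the supremum over the families finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:s2}]
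This time we fix $\lambda=\frac{10}{9}$ and $\kappa=Z/\lambda=0.9\,Z$. Integrating \eqref{eq:shellbound} against the probability measure $\dr\sigma/Z$ and taking the supremum over the families, we get
\[
S(0)\le\frac\kappa\lambda\int_0^\infty F(\lambda,\kappa R)\,\dr\sigma(R).
\]
Since $\kappa=\int\lambda^{-1}\,\dr\sigma$, Lemma \ref{lem:tangent} and Proposition \ref{prop:M}(ii) now give
\[
A(V)-S(0)\ge\kappa\int_0^\infty M(\lambda,\kappa R)\,\dr\sigma(R)\ge0.0436\,\kappa Z-0.068\sqrt\kappa\int_0^\infty\frac{\dr\sigma(R)}{\sqrt R}-0.2\,\Phi.
\]
By the Cauchy--Schwarz inequality, the last integral is at most $\sqrt{Z\Phi}$, and the result follows.
\end{proof}

\section{Proof of Theorem \ref{thm:heavy}}\label{sec:heavy}

From now on we write $z:=Z^{1/3}$. We first sharpen Corollary \ref{cor:hartree} for neutral atoms.

\begin{prop}\label{prop:gap}
If $\Tr\Gamma\le Z$, then
\[
\mathcal{E}_Z(\Gamma)\ge-e_0z^7+g(z)z^5,\qquad g(z):=0.078\,z-0.124-\frac{0.36}{z}.
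\]
\end{prop}

\begin{proof}
For $N=Z$ we have $\mu=0$ and $\int\rho^\TF=Z$. By Newton's theorem, $V^\TF$ is of the form \eqref{eq:shells} with $\dr\sigma=4\pi R^2\rho^\TF(R)\,\dr R$, and so $\Phi=\int\rho^\TF/|x|$. Using $\rho^\TF$ as a trial density for another nuclear charge $Z'>0$ gives
\[
E^\TF(Z')\le E^\TF(Z)-(Z'-Z)\Phi.
\]
Hence $\Phi=-\frac{\dr}{\dr Z}E^\TF(Z)=\frac73e_0z^4<0.9\,z^4$. It remains to insert Theorem \ref{thm:LTrem} into \eqref{eq:hartreegap}.
\end{proof}

Let $\Psi$ be a normalised state in the form domain of $H_{N,Z}$, where $N\le Z$. Denote by $\Gamma$ its one-particle density matrix, by $\rho$ its density, and by $T$ its kinetic energy. We use the Lieb--Oxford inequality \cite{LO} with the constant from \cite{LLS},
\begin{equation}\label{eq:LO}
\Big\langle\Psi,\sum_{i<j}\frac{1}{|x_i-x_j|}\Psi\Big\rangle\ge D(\rho)-1.58\int\rho^{4/3},
\end{equation}
and the dual form of \eqref{eq:LT} with the constant from \cite{FHJN},
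\begin{equation}\label{eq:kinetic}
T\ge1.456^{-2/3}K\int\rho^{5/3}\ge4.46\int\rho^{5/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:heavy}]
By the Cauchy--Schwarz inequality and \eqref{eq:kinetic}, for every $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:exchange}
1.58\int\rho^{4/3}\le1.58\sqrt{\frac{ZT}{4.46}}\le\varepsilon T+\frac{0.14\,Z}{\varepsilon}.
\end{equation}
Let $\Gamma_\varepsilon$ be the dilation of $\Gamma$ which multiplies the kinetic energy by $(1-\varepsilon)^2$ and the Coulomb terms by $1-\varepsilon$. Then \eqref{eq:LO} and \eqref{eq:exchange} imply
\[
(1-\varepsilon)\langle\Psi,H_{N,Z}\Psi\rangle\ge\mathcal{E}_Z(\Gamma_\varepsilon)-\frac{0.14\,Z}{\varepsilon}.
\]
Applying Proposition \ref{prop:gap} to $\Gamma_\varepsilon$, taking the infimum over $\Psi$, and choosing $\varepsilon=0.6/z^2$, we obtain
\[
(1-\varepsilon)\left(E(N,Z)+e_0z^7\right)\ge g(z)z^5-\varepsilon e_0z^7-\frac{0.14\,z^3}{\varepsilon}\ge\left(g(z)-0.465\right)z^5.
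\]
If $Z\ge552$, then $z>8.2$. As $g$ is increasing and $g(8.2)>0.471$, the right-hand side is positive.
\end{proof}

\begin{remark}
The final bound in \eqref{eq:exchange} also holds with the original constant $1.68$ of \cite{LO} in place of $1.58$, provided that \cite{RS} is used in place of \cite{FHJN}. So either pair of references suffices.
\end{remark}

\section{The lighter atoms: proof of Theorem \ref{thm:light}}\label{sec:light}

We now screen the nucleus by the cloud which produces the Hulth\'en potential. This loses about six per cent in the term of order $Z^{7/3}$, but retains the whole Scott correction. The repulsion is handled by Onsager's positivity argument \cite{Onsager}, in the spirit of \cite{HLT}. Set
\[
c_0:=\frac{15-\pi^2}{36}<0.1426.
\]

\begin{prop}\label{prop:light}
For $N\le Z$ and all $\eta,m>0$,
\[
-E(N,Z)\le\frac12\sum_{n=1}^\infty\left(Z-n^2\eta\right)_+^2+c_0Z^2\eta\left(1+\frac{\eta^2}{5m^2}\right)+\frac{Zm}{2}.
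\]
\end{prop}

\begin{proof}
Let $\omega(x):=(1-e^{-m|x|})/|x|$. Then $\omega(x)\le1/|x|$, $\omega(0)=m$, and
\[
\widehat\omega(p)=\frac{4\pi m^2}{|p|^2(|p|^2+m^2)}>0.
\]
Let
\[
\psi(x):=\frac{Z}{|x|}-ZY_\eta(|x|)=Z\,\frac{1-B(\eta|x|)}{|x|},\qquad B(t):=\frac{t}{e^t-1}.
\]
This function is continuous and vanishes at infinity, and $\Delta\psi=-Z\eta^2B''(\eta|x|)/|x|$ belongs to $L^1\cap L^2$. In particular, $\widehat\psi$ is integrable. Given points $x_1,\dots,x_N$, put $\nu(p):=\sum_je^{ip\cdot x_j}$. Integrating the inequality
\[
\operatorname{Re}\left(\widehat\psi\,\nu\right)\le\frac12\widehat\omega|\nu|^2+\frac{|\widehat\psi|^2}{2\widehat\omega}
\]
against $(2\pi)^{-3}\,\dr p$, we get
\begin{equation}\label{eq:onsager}
\sum_{j=1}^N\psi(x_j)\le\sum_{i<j}\frac{1}{|x_i-x_j|}+\frac{Nm}{2}+\frac{1}{8\pi}\int_{\R^3}\left(|\nabla\psi|^2+\frac{|\Delta\psi|^2}{m^2}\right)\dr x.
\end{equation}
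In polar coordinates, the last term equals
\[
\frac{Z^2\eta}{2}\int_0^\infty B'(t)^2\,\dr t+\frac{Z^2\eta^3}{2m^2}\int_0^\infty B''(t)^2\,\dr t=c_0Z^2\eta\left(1+\frac{\eta^2}{5m^2}\right).
\]
Here we have used
\[
\int_0^\infty B'(t)^2\,\dr t=\frac{15-\pi^2}{18},\qquad\int_0^\infty B''(t)^2\,\dr t=\frac{15-\pi^2}{90},
\]
which follow by repeated integration by parts from $Y_1'=-Y_1^2-Y_1$ and $\int_0^\infty B(t)\,\dr t=\pi^2/6$.

By \eqref{eq:onsager} and the Pauli principle,
\[
-E(N,Z)\le2\Tr(-\Delta-ZY_\eta)_-+c_0Z^2\eta\left(1+\frac{\eta^2}{5m^2}\right)+\frac{Zm}{2}.
\]
Finally, \eqref{eq:sep}, Lemma \ref{lem:hulthen}, and the identity $\sum_{\ell<n}(2\ell+1)=n^2$ give
\[
2\Tr(-\Delta-ZY_\eta)_-\le2\sum_{n=1}^\infty n^2\left(\frac{Z}{2n}-\frac{n\eta}{2}\right)_+^2=\frac12\sum_{n=1}^\infty\left(Z-n^2\eta\right)_+^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:light}]
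By \eqref{eq:e0}, it suffices to show that $-E(N,Z)/Z^2<0.384\,z$. Take $\eta=Zv^2$ and $m=\eta z/2$ in Proposition \ref{prop:light}, where $v>0$. Since $\frac45c_0+\frac14<0.3641$, we get
\begin{equation}\label{eq:light}
-\frac{E(N,Z)}{Z^2}\le\frac12\sum_{n=1}^\infty\left(1-n^2v^2\right)_+^2+v^2\left(0.1426\,z^3+0.3641\,z\right).
\end{equation}
There are three cases.

\begin{description}
\item[Case $Z=1$.] Here $E(1,1)=-\frac14>-0.384$.

\item[Case $Z=2$.] With $v=\frac12$, the right-hand side of \eqref{eq:light} is less than $0.468$, whereas $0.384\,z>0.483$.

\item[Case $3\le Z\le551$.] Here $1.4<z<8.2$. Set $p(z):=0.1426\,z^3+0.3641\,z+\frac1{12}$. By \eqref{eq:sum2} and \eqref{eq:light},
\[
-\frac{E(N,Z)}{Z^2}\le\min_{v>0}\left(\frac{4}{15v}+p(z)v^2\right)-\frac14=\left(0.48\,p(z)\right)^{1/3}-\frac14.
\]
It is therefore enough to check that the cubic polynomial
\[
q(z):=\left(0.384\,z+0.25\right)^3-0.48\,p(z)
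\]
is positive on $[1.4,8.2]$. Its leading coefficient is negative, and
\[
q(0)<0,\qquad q(1.4)>0.488-0.473>0,\qquad q(8.2)>39.26-39.22>0.
\]
So its three roots lie in $(-\infty,0)$, $(0,1.4)$, and $(8.2,+\infty)$, and $q>0$ on $[1.4,8.2]$.\qedhere
\end{description}
\end{proof}

\end{document}
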